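\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{quest}[prop]{Question}

\renewcommand{\SS}{\mathbf{S}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\CPb}{\overline{\mathbf{CP}}{}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
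\DeclareMathOperator{\Per}{Per}

\begin{document}

\title{Stabilizing 4-manifolds to positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$ we construct a closed spin 4-manifold that admits positive scalar curvature after connected sum with $k$ copies of $\SS^2\times\SS^2$, but not with fewer. The lower bound depends only on the homotopy type. In a second family of examples it also holds for every finite cover.
\end{abstract}

\maketitle

\section{Introduction}

All manifolds below are smooth, and we call a manifold \emph{PSC} if it admits a metric of positive scalar curvature. A $p$-surgery on a $4$-manifold replaces $\SS^p\times B^{4-p}$ by $B^{p+1}\times\SS^{3-p}$. In high dimensions, a classical theorem reduces the PSC property to a matter of bordism.

\begin{theo}[{\cite{SY,GL}; see \cite[Sections 3, 4]{RS}}]\label{theo:surgery}
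Surgeries of codimension at least $3$ preserve the PSC property. A closed, connected, spin manifold $M$ of dimension at least $5$ is PSC if it is spin bordant over $B\pi_1(M)$ to a PSC manifold.
\end{theo}

Seiberg--Witten theory shows that the second assertion fails in dimension $4$. The usual remedy for such failures, going back to Wall \cite{Wall}, is to stabilize. For a closed, connected $4$-manifold $M$, set
\[ s(M):=\inf\{j\geq0: M\# j(\SS^2\times\SS^2)\text{ is PSC}\}\in\{0,1,\ldots,\infty\}. \]
By Theorem \ref{theo:surgery}, $M\#j(\SS^2\times\SS^2)$ is PSC exactly when $j\geq s(M)$. For scalar curvature, the problem of whether one stabilization is enough reads:

\begin{quest}\label{quest:main}
If $s(M)$ is finite, must $s(M)\leq1$? Is there any universal bound, at least after changing the smooth structure of $M$?
\end{quest}

We know of no earlier example with $1<s(M)<\infty$. The Seiberg--Witten invariants of a manifold with $b^+>0$ vanish after one stabilization, and Hanke--Kotschick--Wehrheim \cite{HKW} showed that many simply connected symplectic manifolds become standard after one. The closest result that we are aware of is:

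\begin{theo}[Kumar--Sen \cite{KS}]\label{theo:ks}
Let $M$ be a closed $4$-manifold such that $M\times\SS^1$ is PSC. Then $s(M)<\infty$. If $M$ is also simply connected, then it is homeomorphic to a PSC manifold.
\end{theo}

We answer both parts of Question \ref{quest:main} in the negative.

\begin{theo}\label{theo:main}
For every $k\geq1$ there is a closed, connected, spin $4$-manifold $M_k$, with torsion-free metabelian fundamental group, such that:
\begin{enumerate}
\item[(a)] $s(M_k)=k$.
\item[(b)] $s(M')\geq k$ for every closed $4$-manifold $M'$ that is homotopy equivalent to $M_k\#r\CP^2$ or $M_k\#r\CPb^2$ for some $r\geq0$.
\item[(c)] $M_k$ is spin null-bordant over $B\pi_1(M_k)$, and $M_k\times\SS^1$ is PSC.
\end{enumerate}
\end{theo}

\begin{rema}
Rosenberg's $\SS^1$-stability conjecture says that $M$ is PSC whenever $M\times\SS^1$ is. It is known to fail in dimension $4$; see \cite[Conjecture 1.24, Remark 1.25]{Ros} and the recent examples of LeBrun \cite{LeB}. Kumar--Sen \cite{KS} speculated that exotic smooth structures are the only cause of this failure. Theorem \ref{theo:main} shows that the conjecture stays false if one allows both a homotopy equivalence and any fixed number of stabilizations. By (c), the Rosenberg index of $M_k$ vanishes, so the same goes for the $4$-dimensional analog of the Gromov--Lawson--Rosenberg conjecture.
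\end{rema}

Passing to finite covers does not restore a bound either.

\begin{theo}\label{theo:covers}
For every $k\geq1$ there is a closed, connected, oriented $4$-manifold $N_k$ with $s(N_k)=k$ such that $s(N')\geq k$ for every closed $4$-manifold $N'$ homotopy equivalent to a connected finite cover of $N_k$.
\end{theo}

Both lower bounds come from one obstruction. Let $\sH$ be the smallest class of groups that contains the trivial group, and contains every group acting on a tree with all vertex stabilizers in $\sH$. Trees are simplicial and actions are without inversions. This class contains free abelian groups, right-angled Artin groups and Haken $3$-manifold groups. For a finitely presented group $\pi$, Swan's invariant $\mu_2(\pi)$ \cite{Swan} is the least value of $r_0-r_1+r_2$ over all exact sequences of $\ZZ\pi$-modules
\begin{equation}\label{eq:resolution}
(\ZZ\pi)^{r_2}\to(\ZZ\pi)^{r_1}\to(\ZZ\pi)^{r_0}\to\ZZ\to0.
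\end{equation}
We write $\chi$ for the Euler characteristic and $\sigma$ for the signature.

\begin{theo}\label{theo:obstruction}
Let $M$ be a closed, connected, oriented, PSC $4$-manifold with $\pi_1(M)\in\sH$. Then $\chi(M)-|\sigma(M)|\geq2\mu_2(\pi_1(M))$.
\end{theo}

A stabilization adds $2$ to $\chi$ and preserves $\sigma$ and $\pi_1$. So every closed, connected, oriented $4$-manifold with $\pi_1(M)\in\sH$ satisfies
\begin{equation}\label{eq:lower}
s(M)\geq\mu_2(\pi_1(M))-\tfrac12\big(\chi(M)-|\sigma(M)|\big).
\end{equation}

Here is a sketch of the proofs. Given an action of $\pi_1(M)$ on a tree, we minimize area among equivariant maps into trees. This yields a stable minimal hypersurface whose complementary regions have fundamental groups that fix vertices (Lemma \ref{lemm:tree}). A surgery due to Bamler--Li--Mantoulidis \cite{BLM} turns it into a union of spherical space forms, along which we can cut within the PSC category (Lemma \ref{lemm:cut}). We repeat until every piece has trivial image in $\pi_1(M)$. Each $2$-surgery accounts for one relation and lowers $\chi$ by $2$, which gives Theorem \ref{theo:obstruction}. The manifold $M_k$ is the boundary of a $5$-dimensional handlebody with $k$ handles of index $3$. These lower $\chi$ by $2k$, and we arrange that they leave the fundamental group of the boundary unchanged. The manifold $N_k$ comes from blowing down spheres of positive square in a PSC manifold.

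Our examples have infinite fundamental groups that depend on $k$, so they leave the following open:

\begin{quest}
Is there a simply connected closed $4$-manifold with $1<s(M)<\infty$? Can the finite values of $s$ be unbounded for a fixed fundamental group?
\end{quest}

\textit{Organization of the paper}. Section \ref{sec:warmup} collects elementary facts about handlebodies and groups. Theorem \ref{theo:obstruction} is proved in Section \ref{sec:obstruction} and applied to the geography problem in Section \ref{sec:geography}. Sections \ref{sec:main} and \ref{sec:covers} contain the proofs of Theorems \ref{theo:main} and \ref{theo:covers}. The two geometric lemmas are proved in the appendix.

\section{Warmup: boundaries of handlebodies in 5D}\label{sec:warmup}

Our upper bounds for $s$ come from the following lemma.

\begin{lemm}\label{lemm:handles}
Let $U$ be a compact, connected, oriented $5$-manifold obtained by attaching $k\geq0$ handles of index $3$ to a union $U^\circ$ of handles of index at most $2$. Let $f_1,\ldots,f_k\subset\partial U$ be the belt circles of the $3$-handles.
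\begin{enumerate}
\item[(a)] $\partial U$ is connected, $\chi(\partial U)=2\chi(U)$, $\sigma(\partial U)=0$, and $\pi_1(U)$ is the quotient of $\pi_1(\partial U)$ by the normal closure of the $f_i$.
\item[(b)] $\partial U^\circ$ is PSC.
\item[(c)] If $U$ is spin and every $f_i$ is null-homotopic in $\partial U$, then $s(\partial U)\leq k$.
\end{enumerate}
\end{lemm}

\begin{proof}
Turned upside down, $U$ is obtained from $\partial U$ by attaching $2$-handles along the $f_i$ and handles of higher index. Together with Poincar\'e duality, this gives (a). The manifold $\partial U^\circ$ arises from $4$-spheres by $0$- and $1$-surgeries, so (b) follows from Theorem \ref{theo:surgery}.

It also arises from $\partial U$ by surgery on the $f_i$. Null-homotopic circles in a $4$-manifold form a trivial link. So in (c), $\partial U^\circ$ is the connected sum of $\partial U$ with $k$ $\SS^2$-bundles over $\SS^2$ \cite[Section 5.2]{GS}. These bundles are trivial because $\partial U^\circ$ is spin.
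\end{proof}

We estimate $\mu_2$ with twisted coefficients, as in \cite{Swan,Lustig}. Recall that the deficiency $\df(\pi)$ is the maximum, over finite presentations, of the number of generators minus the number of relators.

\begin{lemm}\label{lemm:swan}
Let $V$ be a one-dimensional representation of a finitely presented group $\pi$ over a field, and let $b_i(\pi;V)=\dim H_i(\pi;V)$. Then
\[ b_0(\pi;V)-b_1(\pi;V)+b_2(\pi;V)\leq\mu_2(\pi)\leq1-\df(\pi). \]
\end{lemm}

\begin{proof}
Tensor the three free modules in \eqref{eq:resolution} with $V$. The resulting complex has Euler characteristic $r_0-r_1+r_2$. It computes $H_0(\pi;V)$ and $H_1(\pi;V)$, and its second homology surjects onto $H_2(\pi;V)$. This proves the first inequality. For the second, take the cellular chains of the universal cover of a presentation complex.
\end{proof}

\begin{rema}\label{rema:class}
Induction over the definition shows that $\sH$ is closed under subgroups. It also shows that groups in $\sH$ are torsion-free, because a finite group acting on a tree fixes a vertex. By Bass--Serre theory, $\sH$ is closed under free products and HNN extensions.
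\end{rema}

\section{The obstruction: decomposition along trees in 4D}\label{sec:obstruction}

The induction below needs a class of manifolds with boundary.

\begin{defi}[Block]
A block is a compact, oriented, possibly disconnected $4$-manifold $\Omega$ whose boundary components, if any, are spherical space forms, and which carries a PSC metric that is a product near $\partial\Omega$. We call such a metric a block metric.
\end{defi}

We consider two \emph{moves} on a compact $4$-manifold equipped with a map $\rho$ to the classifying space $BQ$ of a discrete group $Q$.
\begin{itemize}
\item Perform a $2$-surgery in the interior. Keep $\rho$ outside the excised $\SS^2\times B^2$, and extend it over $B^3\times\SS^1$. An extension exists because $B^3\times\SS^1$ is obtained from its boundary by attaching a $3$-cell and a $4$-cell.
\item Cut along a two-sided spherical space form embedded in the interior, and pull back $\rho$.
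\end{itemize}

The next two lemmas are proved in Appendix \ref{sec:technical}. The first finds the hypersurface to cut along.

\begin{lemm}[Hypersurface lemma]\label{lemm:tree}
Let $\Omega$ be a connected block. Suppose that $\pi_1(\Omega)$ acts on a tree $T$, and that the fundamental groups of the boundary components act trivially. Then there are a block metric and a closed, embedded, two-sided, stable minimal hypersurface $\Sigma$ in the interior of $\Omega$, possibly empty, such that the fundamental group of each component of $\Omega\setminus\Sigma$ fixes a vertex of $T$.
\end{lemm}

The second is the surgery from \cite[Section 4]{BLM}, with the map $\rho$ carried along.

\begin{lemm}[Cutting lemma]\label{lemm:cut}
Let $\Omega$ be a block with a block metric and a map $\rho:\Omega\to BQ$. Let $\Sigma$ be a closed, embedded, two-sided, stable minimal hypersurface in its interior. Then finitely many moves turn $(\Omega,\rho)$ into a block $(\Omega',\rho')$ with the following property. For every component $C'$ of $\Omega'$ there is a component $C$ of $\Omega\setminus\Sigma$ such that $\rho'_*\pi_1(C')$ is conjugate into $\rho_*\pi_1(C)$.
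\end{lemm}

\begin{prop}\label{prop:decomposition}
Let $Q\in\sH$, let $\Omega$ be a block, and let $\rho:\Omega\to BQ$ be a map. Then finitely many moves turn $(\Omega,\rho)$ into a block in which the fundamental group of each component has trivial image in $Q$.
\end{prop}

\begin{proof}
There is nothing to prove for the trivial group. By the minimality of $\sH$, it suffices to treat a group $Q$ acting on a tree $T$ whose vertex stabilizers are torsion-free and satisfy the proposition. Such a $Q$ is torsion-free.

We may assume that $\Omega$ is connected. Its boundary components have finite fundamental groups, which map trivially to $Q$. Thus Lemma \ref{lemm:tree} applies to the induced action on $T$. Lemma \ref{lemm:cut} then gives a block $(\Omega',\rho')$ in which the fundamental group of each component maps into some vertex stabilizer $Q_v$. On that component, $\rho'$ lifts to the covering space $BQ_v$ of $BQ$. Apply the proposition for $Q_v$ to this lift, and project back to $BQ$.
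\end{proof}

\begin{rema}
We do not use the conclusion about first Betti numbers in \cite[Theorem 1.4]{BLM}, and our pieces may have $b_1>0$. For instance, applying Lemma \ref{lemm:cut} to $\SS^2\times\SS^1\subset\SS^2\times\TT^2$ gives $\SS^3\times\SS^1$ minus two balls. This is why Theorem \ref{theo:obstruction} involves $\mu_2$ in place of $1-\df$.
\end{rema}

\begin{proof}[Proof of Theorem \ref{theo:obstruction}]
Let $\pi=\pi_1(M)$ and apply Proposition \ref{prop:decomposition} to the classifying map $M\to B\pi$. Let $\Omega_1,\ldots,\Omega_c$ be the components of the resulting block, and let $\ell$ be the number of $2$-surgeries used.

\textbf{Step I}. Every surgery takes place away from the earlier cuts. We can therefore reglue all the cuts. This gives a closed, connected, oriented manifold $M_0$, obtained from $M$ by $\ell$ successive $2$-surgeries, and a map $\rho_0:M_0\to B\pi$. We have
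\begin{equation}\label{eq:chi}
\chi(M)=\chi(M_0)+2\ell,\qquad\sigma(M)=\sigma(M_0).
\end{equation}

Suppose that $Z'$ is obtained from $Z$ by one $2$-surgery, and let $Z^\circ$ be their common part. Then $\pi_1(Z^\circ)\to\pi_1(Z')$ is an isomorphism, while $\pi_1(Z^\circ)\to\pi_1(Z)$ is onto with kernel normally generated by one element. The maps to $B\pi$ agree on $Z^\circ$. By induction, $(\rho_0)_*:\pi_1(M_0)\to\pi$ is onto, and its kernel is normally generated by $\ell$ elements.

\textbf{Step II}. Let $F$ be the fundamental group of the graph dual to the cuts in $M_0$. By van Kampen's theorem, $\pi_1(M_0)$ is a quotient of
\[ \pi_1(\Omega_1)*\cdots*\pi_1(\Omega_c)*F. \]
Each relation identifies an element of some $\pi_1(\Omega_i)$ with a conjugate of an element of some $\pi_1(\Omega_j)$. Both elements come from a spherical space form, so both have finite order. Set $A_j=H_1(\Omega_j;\ZZ)/\text{torsion}$. We obtain a surjection
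\[ \pi_1(M_0)\to A_1*\cdots*A_c*F, \]
and the ranks of the factors on the right add up to $\beta:=b_1(M_0)$.

The homomorphism $(\rho_0)_*$ kills every $\pi_1(\Omega_j)$, so it factors through this surjection. By Step I, $\pi$ therefore has a presentation with $\beta$ generators and two kinds of relators: the commutators $[a,a']$ of basis elements of a common $A_j$, and $\ell$ further words.

Both $a$ and $a'$ are trivial in $\pi$, so they lift to closed loops in the universal cover of the presentation complex. The $2$-cells over $[a,a']$ thus have zero cellular boundary. Omitting them from the chain complex leaves an exact sequence
\[ (\ZZ\pi)^\ell\to(\ZZ\pi)^\beta\to\ZZ\pi\to\ZZ\to0. \]
Hence $\mu_2(\pi)\leq1-\beta+\ell$. By \eqref{eq:chi},
\[ \chi(M)-|\sigma(M)|=2(1-\beta+\ell)+b_2(M_0)-|\sigma(M_0)|\geq2\mu_2(\pi).\qedhere \]
\end{proof}

\section{A Digression: Geography in 4D}\label{sec:geography}

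Nothing in this section is used later. Mantione--Torres \cite{MT} studied which pairs $(\chi,\sigma)$ occur among PSC $4$-manifolds with a given fundamental group; see also \cite[Section 6]{CZ}. Theorem \ref{theo:obstruction} gives the full answer for many groups.

\begin{coro}\label{coro:geography}
Let $\pi\in\sH$ be finitely presented, with $\mu_2(\pi)=1-\df(\pi)$. A pair of integers $(\chi,\sigma)$ is realized by a closed, connected, oriented, PSC $4$-manifold with fundamental group $\pi$ if and only if
\[ \chi\equiv\sigma\pmod2\qquad\text{and}\qquad\chi-|\sigma|\geq2-2\df(\pi). \]
\end{coro}

\begin{proof}
Necessity follows from Poincar\'e duality and Theorem \ref{theo:obstruction}. Conversely, build a $5$-dimensional handlebody from a presentation of maximal deficiency. By Lemma \ref{lemm:handles}, its boundary realizes $(2-2\df(\pi),0)$. Connected sums with copies of $\CP^2$ and $\CPb^2$ realize the other pairs.
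\end{proof}

Compare this with the recent theorem that closed, oriented PSC manifolds are rationally inessential \cite{OAI}. For a $4$-manifold, that theorem makes $H^2(\pi;\QQ)$ an isotropic subspace of $H^2(M;\QQ)$, whence
\[ \chi(M)-|\sigma(M)|\geq2\big(1-b_1(\pi;\QQ)+b_2(\pi;\QQ)\big). \]
Inessentiality is unaffected by stabilization, so this weaker inequality holds whenever $s(M)<\infty$ and cannot distinguish finite values of $s$. Our examples instead use Lemma \ref{lemm:swan} over finite fields.

\section{Main Theorem: spin examples}\label{sec:main}

We first build a $5$-manifold with one $3$-handle, modeled on the Smale--Williams solenoid. Regard $\SS^1$ and $B^2$ as the unit circle and unit disk in the complex plane. Let $P=\TT^2\times B^2$ and $\eps=\frac1{100}$, and define
\[ \iota:P\to P,\qquad\iota(z,w,\zeta)=\big(z^2,\,w^9,\,\tfrac12zw+\eps\zeta\big). \]
The $18$ pairs $(z,w)$ with a given value of $(z^2,w^9)$ give $18$ distinct, equally spaced values of $zw$. Hence $\iota$ embeds $P$ in its own interior. Let
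\[ W=P\times[0,1]\big/\big((p,1)\sim(\iota(p),0)\big), \]
with corners rounded. If $C=P\setminus\operatorname{int}\iota(P)$, then
\[ \partial W=(C\times\{0\})\cup(\partial P\times[0,1]). \]

Take $p_0=(1,1,1)\in\partial P\times\{0\}$ as base point. Let $a,b,f$ be the three circle factors of $\partial P=\TT^3$, in this order. They commute in $\pi_1(\partial W)$. Let $\gamma$ be the straight segment in $\{(1,1)\}\times B^2$ from $p_0$ to $\iota(p_0)$. Let $t$ be the loop that follows $\gamma$ and then returns to $p_0$ along $\{p_0\}\times[0,1]$.

\begin{lemm}\label{lemm:solenoid}
The manifold $W$ has the following properties.
\begin{enumerate}
\item[(a)] $W$ is parallelizable, $\chi(W)=0$, and
\[ \pi_1(W)=\langle a,b,t\mid[a,b]=1,\ tat^{-1}=a^2,\ tbt^{-1}=b^9\rangle. \]
\item[(b)] $W$ is built from handles of index at most $2$ and a single $3$-handle, whose belt circle is freely homotopic to $f$ in $\partial W$.
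\item[(c)] If the relation $tft^{-1}=f^4$ holds in a homomorphic image of $\pi_1(\partial W)$, then so does $f^{71}=1$.
\end{enumerate}
\end{lemm}

\begin{proof}
In the standard framing of $P$, the differential of $\iota$ is triangular with diagonal $(2,9,\eps,\eps)$. So $\iota$ preserves this framing up to homotopy, and $W$ is parallelizable. The rest of (a) holds because $W$ is the mapping torus of $\iota$.

For (b), thicken the standard handle decomposition of $\TT^2$ to decompositions of $P$ and of $P\times[0,\frac12]$. Attaching $P\times[\frac12,1]$ along its two ends adds a $(q+1)$-handle for each $q$-handle of $P$. The only $3$-handle is the last one, and its belt circle is $\{\mathrm{pt}\}\times\partial B^2\times\{\frac34\}$.

For (c), let $x=\gamma\,\iota(f)\,\gamma^{-1}\in\pi_1(C)$. Its image in $\pi_1(\partial W)$ is $tft^{-1}$.

\begin{claim}\label{clai:generators}
The group $\pi_1(C)$ is generated by $a,b,f,x$, and $[f]=18[x]$ in $H_1(C;\ZZ)$.
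\end{claim}

\begin{proof}
Let $\Theta=\iota(\TT^2\times\{0\})$, so that $C$ is a deformation retract of $P\setminus\Theta$. Let $P'=P\setminus(\Theta\cup(\TT^2\times\{0\}))$. By general position, $\pi_1(P')\to\pi_1(P\setminus\Theta)$ is onto. The set
\[ S=\{(z^2,w^9,rzw):(z,w)\in\TT^2,\ 0<r<\tfrac12\} \]
is a connected, two-sided, properly embedded hypersurface in $P'$. Pushing the last coordinate radially outward deformation retracts $P'\setminus S$ onto $\partial P$. Hence $\pi_1(P')$ is generated by $\pi_1(\partial P)$ and any one loop that crosses $S$ transversely exactly once. The loop $x$ does so, at $(1,1,\frac12-\eps)$.

Next, $C\cap(\{(1,1)\}\times B^2)$ is a disk with $18$ holes and outer boundary $f$. Each inner boundary circle has the form $\iota(\{(z,w)\}\times\partial B^2)$, so it is homologous to $x$ in $C$.
\end{proof}

Suppose that $x$ and $f^4$ have the same image. By Claim \ref{clai:generators}, the image of $\pi_1(C)$ is generated by $a,b,f$, so it is abelian. The relation $[f]=18[x]$ therefore holds in it. This says that $f=f^{72}$.
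\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Set $n=6k$.

\textbf{Step I}. We construct $M_k$. Take the boundary connected sum of $k$ copies $W_1,\ldots,W_k$ of $W$, with loops $a_i,b_i,f_i,t_i$ on the boundary. Attach $4k$ oriented $1$-handles, giving new free generators $c_i,d_i,c_i',d_i'$ for $1\leq i\leq k$. Call the $n$ elements $a_i,b_i,c_i,d_i,c_i',d_i'$ \emph{letters}. For a letter $y$, let
\[ m(y)=9\ \text{ if $y$ is one of the $b_i$ or $d_i'$},\qquad m(y)=2\ \text{ otherwise}. \]
Write $t=t_1$. Attach one $2$-handle for each of the following relations, read in the fundamental group of the boundary:
\begin{enumerate}
\item[(R1)] $t_i=t$ for $2\leq i\leq k$;
\item[(R2)] $tyt^{-1}=y^{m(y)}$ for each of the $4k$ letters $y=c_i,d_i,c_i',d_i'$;
\item[(R3)] $[c_i,d_i]=f_i$ and $[c_i',d_i']=f_i$ for $1\leq i\leq k$;
\item[(R4)] $[y,y']=1$ for each unordered pair of distinct letters other than the $3k$ pairs $\{a_i,b_i\}$, $\{c_i,d_i\}$, $\{c_i',d_i'\}$.
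\end{enumerate}
By general position, all the new handles can be attached away from the $k$ handles of index $3$. Fix a spin structure before attaching the $2$-handles, and give each attaching circle the framing for which it extends. The result is a spin manifold $U$ as in Lemma \ref{lemm:handles}. Define $M_k=\partial U$.

Counting handles gives
\begin{equation}\label{eq:chiU}
\chi(U)=(1-k)-4k+\Big((k-1)+4k+2k+\binom n2-3k\Big)=\binom n2-k.
\end{equation}
The $f_i$ are trivial in $U$. So $\pi:=\pi_1(U)$ is generated by $t$ and the letters, subject to the relations that all letters commute and that $tyt^{-1}=y^{m(y)}$. Thus $\pi$ is an ascending HNN extension of $\ZZ^n$, and
\[ \pi\cong\big(\ZZ[\tfrac12]^{4k}\oplus\ZZ[\tfrac13]^{2k}\big)\rtimes\ZZ. \]
It is torsion-free and metabelian, and it lies in $\sH$.

\textbf{Step II}. We show that each $f_i$ is trivial in $\pi_1(M_k)$. This group is the quotient, by (R1)--(R4), of the free product of the groups $\pi_1(\partial W_i)$ and the free group on the $4k$ new letters. Fix $i$ and drop it from the notation.

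By (R4), $c$ and $d$ commute with $c'$ and $d'$. By (R3), the element $f=[c,d]=[c',d']$ therefore commutes with all four. Using (R2), we compute $tft^{-1}$ in two ways:
\[ tft^{-1}=[c^2,d^2]=f^4,\qquad tft^{-1}=[(c')^2,(d')^9]=f^{18}. \]
Hence $f^{14}=1$. By (R1) and Lemma \ref{lemm:solenoid}(c), the first equation also gives $f^{71}=1$. Since $14$ and $71$ are coprime, $f=1$.

Lemma \ref{lemm:handles} now shows that $\pi_1(M_k)\to\pi$ is an isomorphism and that $s(M_k)\leq k$. In particular, $U$ is a spin null-bordism of $M_k$ over $B\pi_1(M_k)$. Likewise, $U\times\SS^1$ is a spin null-bordism of $M_k\times\SS^1$ over $B(\pi\times\ZZ)$. So $M_k\times\SS^1$ is bordant to $\SS^5$, and is PSC by Theorem \ref{theo:surgery}. This proves (c).

\textbf{Step III}. We bound $\mu_2(\pi)$ from below. The mapping torus of the covering map $\phi:\TT^n\to\TT^n$ with diagonal entries $m(y)$ is a model for $B\pi$. Let $V=\FF_7$, with the letters acting trivially. Let $t$ act by $2^{\pm1}$, with the sign chosen so that the Wang sequence reads
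\[ \cdots\to H_q(\TT^n;\FF_7)\xrightarrow{\,2\phi_*-1\,}H_q(\TT^n;\FF_7)\to H_q(\pi;V)\to H_{q-1}(\TT^n;\FF_7)\to\cdots. \]
Since $9\equiv2\pmod7$, the map $\phi_*$ is multiplication by $2^q$ in degree $q$. So $2\phi_*-1$ is multiplication by $1$, $3$, $0$ in degrees $q=0,1,2$. It follows that $b_0(\pi;V)=b_1(\pi;V)=0$ and $b_2(\pi;V)=\binom n2$. By Lemma \ref{lemm:swan},
\[ \mu_2(\pi)\geq\binom n2. \]

Let $M'$ be as in (b). It is orientable and has fundamental group $\pi$. By Lemma \ref{lemm:handles}(a) and \eqref{eq:chiU},
\[ \chi(M')-|\sigma(M')|=\big(2\chi(U)+r\big)-r=2\binom n2-2k. \]
Now \eqref{eq:lower} gives $s(M')\geq k$. This proves (b), and together with Step II it proves (a).
\end{proof}

\begin{rema}
The presentation of $\pi$ in Step I has deficiency $1-\binom n2$, so Corollary \ref{coro:geography} applies. The least Euler characteristic of a closed, oriented PSC $4$-manifold with this group is exactly $n(n-1)$. For $k=1$ it is $30$, whereas $\chi(M_1)=28$.
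\end{rema}

\section{Proof of Theorem \ref{theo:covers}}\label{sec:covers}

We use an aspherical $3$-dimensional complex with vertex links $\RP^2$. It comes from Davis's construction \cite[Section 1.2]{Davis}, and is of the kind considered by Bestvina--Mess \cite{BM}. We thicken it following the topology of Foscolo's collapsing K3 surfaces \cite{Foscolo}, where the base is $\TT^3/\{\pm1\}$.

\textbf{Step I}. For a finite simplicial complex $L$ with vertex set $I$, let $K_L\subset[-1,1]^I$ be the union of the faces whose set of free coordinates is empty or spans a simplex of $L$. This cube complex is connected, and the link of each vertex is $L$.

We check by induction on $|I|$ that $\pi_1(K_L)\in\sH$. If $I$ is empty, then $K_L$ is a point. Otherwise fix $v\in I$. The set $K_L\cap\{x_v=0\}$ is bicollared. Its complement deformation retracts onto two copies of $K_{L-v}$, each of which is a retract of $K_L$. The graph dual to its preimage in the universal cover is a tree. The group $\pi_1(K_L)$ acts on this tree with vertex stabilizers isomorphic to $\pi_1(K_{L-v})$, which completes the induction.

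Now let $L$ be the barycentric subdivision of a triangulation of $\RP^2$, and write $K=K_L$. As $L$ is a flag complex, $K$ is nonpositively curved by Gromov's criterion, and hence aspherical \cite[Section 1.2, Appendix I]{Davis}. Away from its $\nu=2^{|I|}$ vertices, $K$ is a connected $3$-manifold. The sum of its $3$-cubes is a cycle mod $2$.

\textbf{Step II}. Remove from $K$ an open conical neighborhood of each vertex, and one further open $3$-ball. We obtain a compact, connected $3$-manifold $Y$, bounded by projective planes $R_1,\ldots,R_\nu$ and a sphere $S$.

Plane bundles over $Y$ with oriented total space are classified by their twisted Euler class. This can be any element of $H^2(Y;\ZZ^w)\cong H_1(Y,\partial Y;\ZZ)$, where $w=w_1(Y)$. Choose arcs $\gamma_i$ from $S$ to $R_i$, and let $E\to Y$ be the disk bundle with Euler class dual to $2\sum_i\gamma_i$. Up to sign, its Euler number is $2$ on each $R_i$ and $2\nu$ on $S$.

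The standard projective planes in $\SS^4$ have normal Euler numbers $\pm2$ \cite{Massey}. Hence $E|_{R_i}$ is diffeomorphic to a tubular neighborhood of one of them in $\partial B^5$. Glue a $5$-ball to $E$ along each $E|_{R_i}$ in this way. This gives a compact, oriented $5$-manifold $U$, homotopy equivalent to $K$ minus an open $3$-ball. So
\[ \pi_1(U)=\pi_1(K),\qquad\chi(U)=\chi(K)+1. \]

The manifold $Y$ is a connected cobordism between the nonempty surfaces $\bigcup_iR_i$ and $S$, so it needs only $1$- and $2$-handles. The part of $E$ over a $q$-handle is a $5$-dimensional $q$-handle. Thus $U$ is built from the $5$-balls by attaching $1$- and $2$-handles. By Lemma \ref{lemm:handles}, $\partial U$ is PSC, and
\[ \pi_1(\partial U)=\pi_1(K),\qquad\chi(\partial U)=2\chi(K)+2,\qquad\sigma(\partial U)=0. \]

The zero section over $S$ is an embedded sphere in $\partial U$. Orient $U$ so that its self-intersection is $+2\nu$. Blowing up $2\nu-1$ points on it yields a sphere of self-intersection $+1$, whose tubular neighborhood is a punctured $\CP^2$. Therefore
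\[ \partial U\#(2\nu-1)\CPb^2\cong N^\circ\#\CP^2 \]
for a closed, oriented $4$-manifold $N^\circ$. Let $N=N^\circ\#\CPb^2$. Then
\begin{equation}\label{eq:N}
\pi_1(N)=\pi_1(K),\qquad\chi(N)=2\chi(K)+2\nu+1,\qquad\sigma(N)=-2\nu-1.
\end{equation}
Since $\CPb^2\#(\SS^2\times\SS^2)\cong\CP^2\#2\CPb^2$, the manifold
\[ N\#(\SS^2\times\SS^2)\cong\partial U\#(2\nu+1)\CPb^2 \]
is PSC.

\textbf{Step III}. Let $N_k$ be the oriented connected sum of $k$ copies of $N$. By Step II, $s(N_k)\leq k$. The wedge $K_k$ of $k$ copies of $K$ is a classifying space for $\pi_1(N_k)$, and \eqref{eq:N} gives
\[ \chi(N_k)-|\sigma(N_k)|=2k\chi(K)-2(k-1)=2\chi(K_k). \]

Let $N'$ be homotopy equivalent to a connected finite cover of $N_k$, and let $K'$ be the corresponding cover of $K_k$. The group $\pi'=\pi_1(N')=\pi_1(K')$ lies in $\sH$ by Remark \ref{rema:class}. Both $\chi$ and $\sigma$ are multiplicative under finite covers, so $\chi(N')-|\sigma(N')|=2\chi(K')$.

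The $3$-cubes of $K'$ lying over any one wedge summand form a nonzero cycle mod $2$. These $k$ cycles have no $3$-cube in common, and $K'$ is $3$-dimensional. Hence $b_3(K';\FF_2)\geq k$. Lemma \ref{lemm:swan} gives
\[ \mu_2(\pi')\geq\chi(K')+b_3(K';\FF_2)\geq\chi(K')+k. \]
By \eqref{eq:lower}, $s(N')\geq k$. In particular, $s(N_k)=k$.\qed

\appendix

\section{Technical lemmas}\label{sec:technical}

It remains to prove Lemmas \ref{lemm:tree} and \ref{lemm:cut}. Both proofs use the following result. Part (a) is due to Schoen--Yau \cite{SY}. Part (b) is \cite[Lemma 4.1]{BLM}, which rests on work of Li--Mantoulidis \cite{LM} and Bamler--Kleiner \cite{BK}.

\begin{lemm}\label{lemm:neck}
Suppose that a closed, two-sided hypersurface $\Sigma$, embedded in an oriented Riemannian $4$-manifold $(X,g)$ of positive scalar curvature, is minimal and stable.
\begin{enumerate}
\item[(a)] The conformal Laplacian of the induced metric on $\Sigma$ is positive. In particular, $\Sigma$ is PSC.
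\item[(b)] For any PSC metric $h$ on $\Sigma$, one can change $g$ within a tubular neighborhood of $\Sigma$ to a PSC metric in which $\Sigma$ has a neighborhood isometric to $(\Sigma,h)\times(-2,2)$.
\end{enumerate}
\end{lemm}

The metric in (b) is obtained by inserting a cylinder along $\Sigma$ and smoothing the seams locally. So the tubular neighborhood may be prescribed.

\begin{proof}[Proof of Lemma \ref{lemm:cut}]
We follow Step I in \cite[Section 4]{BLM}. By Lemma \ref{lemm:neck}(a) and Perelman's classification of oriented PSC $3$-manifolds \cite{Per}, $\Sigma$ is obtained from a disjoint union of spherical space forms by $0$-surgeries. For every small $\eps>0$, the construction of \cite{GL} gives a PSC metric $h$ on $\Sigma$ in which each surgery neck contains a round cylinder $\SS^2_\eps\times(-2,2)$ of radius $\eps$. Apply Lemma \ref{lemm:neck}(b) with this $h$.

Each neck now lies in a region isometric to $\SS^2_\eps\times(-2,2)^2$. Take polar coordinates $(r,\theta)$ on the square, with $\Sigma$ lying over the line $\theta\in\{0,\pi\}$. Replace the set $\{r\leq1\}$ by $B^3\times\SS^1$, with the metric
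\[ dr^2+\varphi(r)^2g_{\SS^2}+\psi(r)^2d\theta^2,\qquad\tfrac18\leq r\leq1. \]
Here $\psi$ is a smooth, positive, convex function, independent of $\eps$, that is constant for $r\leq\frac14$ and equals $r$ for $r\geq\frac12$. The function $\varphi$ equals $\eps$ for $r\geq\frac14$. On $[\frac18,\frac14]$ it is chosen so that $dr^2+\varphi^2g_{\SS^2}$ is a smooth PSC metric on a $3$-ball.

For $r\leq\frac14$ the new metric is a PSC product. For $r\geq\frac14$ its scalar curvature is $2\eps^{-2}-2\psi''/\psi$, which is positive for small $\eps$. So these $2$-surgeries preserve positive scalar curvature.

They replace $\Sigma$ by a hypersurface $\Sigma'$ in which each neck has been cut and capped by $B^3\times\{0,\pi\}$. Thus $\Sigma'$ is a union of spherical space forms. It is totally geodesic, being locally the fixed set of a reflection. The Ricci curvature in its normal direction is $-\psi''/\psi\leq0$ on the caps and zero elsewhere, so it is stable. Apply Lemma \ref{lemm:neck}(b) to $\Sigma'$ and cut along $\Sigma'$. This gives a block $\Omega'$.

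To obtain $\Omega'$ from $\Omega$ cut along $\Sigma$, one removes copies of $\SS^2\times(\text{half-disk})$ from a collar of the boundary, and then attaches $3$-handles $B^3\times[0,\pi]$ along $\SS^2\times[0,\pi]$. The $3$-handles change neither the components nor their fundamental groups, and $\rho'=\rho$ away from them. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemm:tree}]
The argument is in the spirit of the least area surfaces of Freedman--Hass--Scott \cite{FHS} and the minimal tracks of Dunwoody \cite{Dun}. Since $T$ need not be locally finite, we let the tree vary in the minimization. We use standard facts on sets of finite perimeter and area minimizers from \cite{Maggi,Simon}.

\textbf{Step I}. We set up the variational problem. Fix a block metric. If $\Omega$ is closed, let $X=\Omega$. Otherwise let
\[ X=\Omega\cup(\partial\Omega\times[0,\Lambda])\cup\Omega \]
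be the double with product necks of length $\Lambda$, to be chosen in Step IV. The group $G=\pi_1(X)$ acts on $T$ through the folding map $X\to\Omega$. Let $\tilde X$ be the universal cover.

Let $\sT$ be the class of $G$-trees $T'$ such that every finitely generated subgroup of $G$ that fixes a vertex of $T'$ also fixes a vertex of $T$. Consider measurable, equivariant maps $u$ from $\tilde X$ to the vertex set of some $T'\in\sT$, with countably many values. For an edge $e$ of $T'$, let $E_e$ be the preimage of one of the two half-trees bounded by $e$. Let $P_e=\Per(E_e;\cdot)$ be its perimeter measure, which is the same for both half-trees. We call $u$ a \emph{competitor} if $\sum_eP_e$ is locally finite. This measure is $G$-invariant, and we denote the mass of its quotient on $X$ by $\cA(u)$. Equivalently,
\begin{equation}\label{eq:energy}
\cA(u)=\sum_e\int\eta\,dP_e,
\end{equation}
where $\eta\geq0$ is a continuous, compactly supported function whose $G$-translates sum to $1$.

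Competitors exist. Triangulate both copies of $\Omega$, and equivariantly assign a vertex of $T$ to each lifted $4$-simplex and each lifted neck. This is possible because the stabilizer of a lifted neck acts trivially on $T$. For this map, $\cA$ is a finite sum of areas of $3$-simplices weighted by distances in $T$. Hence
\begin{equation}\label{eq:bound}
\inf\cA\leq A_0,\quad\text{with $A_0$ independent of $\Lambda$}.
\end{equation}

\textbf{Step II}. We show that the infimum is attained. Let $u_i:\tilde X\to T_i$ be a minimizing sequence, and set
\[ d_i(x,y)=\dist(u_i(x),u_i(y))=\sum_{e\subset T_i}|1_{E_e}(x)-1_{E_e}(y)|. \]
Let $D\Subset\tilde X$ be a smooth connected domain. Then $\sum_eP_e(D)$ is bounded independently of $i$. On $D\times D$, the summand for $e$ has total variation at most $2|D|P_e(D)$. By the relative isoperimetric inequality, its integral is at most $C_DP_e(D)$. So $(d_i)$ is bounded in $BV_{\mathrm{loc}}(\tilde X\times\tilde X)$. After passing to a subsequence, $d_i$ converges almost everywhere to a finite, integer-valued function $d$.

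For almost every $x$, we have $d_i(x,\cdot)\to d(x,\cdot)$ almost everywhere. For such $x$, the level sets $L_i(x)=\{d_i(x,\cdot)=0\}$ of $u_i$ converge in $L^1_{\mathrm{loc}}$ to $L(x)=\{d(x,\cdot)=0\}$. Call $x$ \emph{good} if, in addition, $|L(x)|>0$.

Almost every $x$ is good. Indeed, the perimeter of $u_i^{-1}(v)$ is at most the sum of $P_e$ over the edges at $v$. So the perimeters in $D$ of all level sets of $u_i$ have bounded sum. A level set $L$ with $|L\cap D|\leq\delta\leq\frac12|D|$ satisfies $|L\cap D|\leq C_D\delta^{1/4}\Per(L;D)$. Summing gives
\[ \big|\{x\in D:|L_i(x)\cap D|\leq\delta\}\big|\leq C\delta^{1/4}, \]
with $C$ independent of $i$ and $\delta$. Now apply Fatou's lemma and let $\delta\to0$.

Fix a nonprincipal ultrafilter $\omega$, and let $T_\omega$ be the ultraproduct of the graphs $T_i$. It is a forest, on which $G$ acts without inversions. Distances in it are $\omega$-limits of distances. Set $u(x)=[u_i(x)]\in T_\omega$, which defines an equivariant map.

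If $x$ is good, then $\dist(u(x),u(y))=d(x,y)<\infty$ for almost every $y$. In particular, $u^{-1}(u(x))$ agrees with $L(x)$ up to a null set, so it is measurable and has positive measure. Consequently $u$ takes countably many values at good points, and these lie in a single component $T'$ of $T_\omega$. This component is $G$-invariant. If a finitely generated subgroup fixes a vertex $[v_i]$, then it fixes $v_i$ for $\omega$-almost every $i$. Thus $T'\in\sT$. After a change on an invariant null set, $u$ is an equivariant map to $T'$ with countably many values.

Let $e=[e_i]$ be an edge of $T'$, and choose the half-trees compatibly. A good point lies in $E_e$ if and only if it lies in $E_{e_i}$ for $\omega$-almost every $i$. Finitely many sets $L(x)$ with $x$ good cover all but an arbitrarily small part of $D$, and $L_i(x)\to L(x)$ for each of them. Hence $E_{e_i}\to E_e$ in $L^1(D)$ along $\omega$.

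Finitely many distinct edges of $T'$ are represented by distinct edges of $T_i$ for $\omega$-almost every $i$. By lower semicontinuity of perimeter, every finite partial sum in \eqref{eq:energy} is therefore at most $\lim_i\cA(u_i)$. So $u$ is a minimizing competitor.

\textbf{Step III}. We prove regularity and stability. Let $B\subset\tilde X$ be a small ball whose closure is disjoint from its other translates. Let $e$ be an edge with endpoints $v_\pm$, and let $E=E_e$ be the preimage of the half-tree containing $v_+$. Let $F$ minimize $\Per(\,\cdot\,;\overline B)$ among the sets that agree with $E$ outside $B$. Define $u'$ on $B$ by
\[ u'=v_+\text{ on }F\setminus E,\qquad u'=v_-\text{ on }E\setminus F,\qquad u'=u\text{ elsewhere}. \]
Extend it equivariantly to $G\cdot B$, and by $u$ to the rest of $\tilde X$.

Near $\overline B$, this replaces $E$ by $F$. Let $e'$ be an edge on the $v_+$ side of $e$, and let $E'\subset E$ be the preimage of its half-tree not containing $e$. Then $E'$ is replaced by $E'\cap F$. We have
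\[ \Per(E'\cap F;\overline B)+\Per(E'\cup F;\overline B)\leq\Per(E';\overline B)+\Per(F;\overline B). \]
The set $E'\cup F$ agrees with $E$ outside $B$, so its perimeter in $\overline B$ is at least that of $F$. Hence $\Per(E'\cap F;\overline B)\leq\Per(E';\overline B)$. The same argument, applied to the complements of $E$ and $F$, handles the edges on the $v_-$ side. Therefore
\[ \cA(u')\leq\cA(u)+\Per(F;\overline B)-\Per(E;\overline B). \]
Since $u$ is a minimizer, $E$ minimizes perimeter in $B$.

As $\dim X=4$, each $\Sigma_e=\operatorname{spt}P_e$ is a smooth, embedded minimal hypersurface. By the monotonicity formula and $\cA(u)<\infty$, only finitely many $\Sigma_e$ meet a given compact set. Any two edges bound nested half-trees. By the strong maximum principle, $\Sigma_e$ and $\Sigma_{e'}$ thus coincide near any common point.

It follows that $\tilde\Sigma=\bigcup_e\Sigma_e$ covers a closed, embedded minimal hypersurface $\Sigma_X\subset X$. The map $u$ is almost everywhere constant on each component of $\tilde X\setminus\tilde\Sigma$. Moreover,
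\begin{equation}\label{eq:area}
\cA(u)=\sum_Sm_S\area(S),
\end{equation}
where $S$ runs over the components of $\Sigma_X$, and $m_S\geq1$ is the distance between the values of $u$ on the two sides of a lift of $S$. The fundamental group of each component of $X\setminus\Sigma_X$ is finitely generated and fixes a vertex of $T'$. So it fixes a vertex of $T$.

Composing $u$ with lifted isotopies of $X$ shows that every two-sided $S$ is stable. Suppose that $S$ is one-sided. The stabilizer of a lift of $S$ preserves the pair of values of $u$ on its two sides, and some element exchanges them. As there are no inversions, $m_S$ is even and the stabilizer fixes the middle vertex. So $\pi_1(S)$ also fixes a vertex of $T$.

Let $\hat S$ be the two-sided double cover of $S$, and let $\xi>0$ be a first eigenfunction of its Jacobi operator. For small $\tau>0$, the normal graph $\hat S_\tau$ of $\tau\xi$ bounds a tubular neighborhood of $S$. On each lift of this neighborhood, redefine $u$ to be the corresponding middle vertex. This changes $\cA$ by $\frac12m_S(\area(\hat S_\tau)-\area(\hat S))$, which must be nonnegative. Hence $\hat S$ is stable.

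\textbf{Step IV}. We return to $\Omega$. Let $Y\times[0,\Lambda]$ be a neck. By the monotonicity formula, a closed minimal hypersurface that meets every slice $Y\times\{\tau\}$ has area at least $c(\Lambda-2)$, with $c>0$ independent of $\Lambda$. In view of \eqref{eq:bound} and \eqref{eq:area}, we can choose $\Lambda$ so large that $\Sigma_X$ misses a slice of every neck.

A component of $\Sigma_X$ that meets a closed neck then touches some slice from one side. By the strong maximum principle, it equals that slice. Let $\Sigma$ be the union of the components contained in the interior of the first copy of $\Omega$. No other component meets that interior. So the fundamental group of each component of $\Omega\setminus\Sigma$ fixes a vertex of $T$.

Finally, we remove the one-sided components. Let $S$ be one of them, and let $\kappa$ be the deck involution of $\hat S$. The positive first eigenfunction of the conformal Laplacian of $\hat S$ is $\kappa$-invariant. So Lemma \ref{lemm:neck}(a) gives a $\kappa$-invariant PSC metric $h$ on $\hat S$.

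Apply Lemma \ref{lemm:neck}(b), with this $h$, inside the double cover of a small tubular neighborhood of $S$. Keep one side of $\hat S$, and glue its boundary to itself by $\kappa$. This gives a block metric on $\Omega$, unchanged outside the tubular neighborhood, in which $S$ has a neighborhood isometric to
\[ (\hat S,h)\times(-2,2)\big/\big((x,\tau)\sim(\kappa x,-\tau)\big). \]
Replace $S$ in $\Sigma$ by $\hat S\times\{1\}$, which is two-sided, minimal and stable. The only new complementary region retracts onto $S$, and $\pi_1(S)$ fixes a vertex of $T$ by Step III. Doing this for each one-sided component completes the proof.
\end{proof}

\end{document}
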